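\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bZ{{\mathbb Z}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\pO{{\mathcal O}}
\def\pP{{\mathcal P}}
\def\pG{{\mathcal G}}
\def\pL{{\mathcal L}}
\def\pM{{\mathcal M}}
\def\pH{{\mathcal H}}
\def\sO{{\mathsf O}}
\def\db{{\bar\partial}}
\def\ve{{\mathbf e}}
\def\e{{\epsilon}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

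\title{$G$-instantons on ALF spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Instantons of finite action on every ALF gravitational instanton are classified by holomorphic data, for every compact connected gauge group and every holonomy at infinity. Each such instanton is asymptotic to a Dirac model, and scattering identifies the framed instantons with framed parahoric bundles on a rational surface. On $\bR^3\times S^1$ this proves, for all simple simply connected groups, the correspondence between calorons and rational curves in the affine flag variety proposed by Garland and Murray. The theorem also covers the multi-Taub--NUT spaces and the dihedral spaces, among them the Atiyah--Hitchin manifold.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this article is to classify the instantons of finite action on ALF gravitational instantons. These spaces are $\bR^3\times S^1$, the multi-Taub--NUT spaces, and the dihedral spaces $D_m$, the first of which is the Atiyah--Hitchin manifold. Throughout, $G$ is a compact connected Lie group with complexification $G^c$. An \emph{instanton} is a $G$-connection which is anti-self-dual for the hyperk\"ahler orientation.

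Once a complex structure is chosen, an ALF space $X$ compactifies to a rational surface $\overline X$ fibred over $\bP^1$. The possible behaviours of an instanton at infinity are labelled by \emph{types} $\tau$. A type consists of a holonomy parameter $\alpha$, a cocharacter $\nu$ and, in the dihedral case, a lift of an involution. The main theorem is the following.

\begin{theorem}\label{main}
Let $X$ be an ALF gravitational instanton, with any one of its complex structures.
\begin{enumerate}
\item[(a)] Every $G$-instanton of finite action on $X$ admits a framing of some type $\tau$.
\item[(b)] For every $\tau$, scattering defines a bijection
\[\pH:\pM_\tau(G,X)\longrightarrow \pM^{par}_\tau(G^c,\overline X)\]
from the framed instantons of type $\tau$ to the framed parahoric bundles of type $\tau$.
\end{enumerate}
\end{theorem}

In plainer terms, suppose that $X$ is not dihedral and that the holonomy at infinity is generic. Then $\overline X\setminus X$ consists of one fibre and two sections. A framed instanton is the same thing as an algebraic $G^c$-bundle on $\overline X$, trivialized along the fibre, with a flag of prescribed degree along each section which is standard where that section meets the fibre. No further stability condition is needed. Instantons on $\bR^3\times S^1$ are called calorons, and for them the theorem takes the following form.

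\begin{cor}\label{GMcor}
Let $G$ be simple and simply connected, and let $\alpha$ lie in the interior of the fundamental alcove. The framed $G$-calorons with holonomy parameter $\alpha$, of all charges, are in bijection with the based rational maps from $\bP^1$ to the affine flag variety of $G^c$.
\end{cor}

The method is the one used by Smith \cite{Sm} for singular $G$-monopoles on $S^1\times\Sigma$, following Charbonneau and Hurtubise \cite{CH}. Scattering extracts holomorphic data in which the boundary conditions are recorded by cocharacters. In the other direction, Dirac metrics are patched into an approximate solution, which is corrected by a heat flow inside $G^c/G$. The Hopf fibration, introduced into this subject by Kronheimer \cite{Kr} and Pauly \cite{Pa}, shows that solutions really are of Dirac type. In the present setting the Dirac behaviour occurs at infinity, the scattering takes place along cylinders, and the Hopf fibration is applied outside a large ball.

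The problem goes back to Donaldson \cite{Do84}, who identified framed instantons on $\bR^4$ with framed bundles on $\bP^2$. Bando \cite{Ba} extended this to ALE spaces, and Jarvis \cite{Ja} identified Euclidean $G$-monopoles with rational maps to flag varieties. Garland and Murray \cite{GM} viewed calorons as monopoles for the loop group, which led to the conjecture proved in Corollary \ref{GMcor}. It reappears in the theory of Coulomb branches \cite[Section 1]{BFN}. It was proved for $SU(2)$ by Charbonneau and Hurtubise \cite{CH08,CH10} and for $SU(n)$ by Takayama \cite{Ta}. On multi-Taub--NUT spaces, Cherkis and Hurtubise \cite{ChH} developed the holomorphic description for the classical groups, and Cherkis, Larra\'in-Hubach and Stern \cite{CLS1,CLS3} proved that bows give all unitary instantons with generic holonomy. These works rest on the Nahm transform, which is not available for the exceptional groups.

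For unitary groups on the non-dihedral spaces, the abelian asymptotic form in Theorem \ref{main}(a) is due to \cite{CLS1} for generic holonomy and to Cherkis and Stern \cite{CS} in general. It is proved here for all $G$ and $X$. To our knowledge, part (b) is new for the exceptional groups, for general non-generic holonomy, and, already for $SU(2)$, on the dihedral spaces. Moduli spaces are treated as sets, and no claim is made about their topology or metric.

Section 2 describes ALF spaces, their compactification and the Dirac models. The two moduli spaces and the map $\pH$ are defined in Section 3. Part (a) of the theorem is proved in Section 4 and part (b) in Section 5. The last section rewrites the holomorphic data in terms of parabolic bundles and rational maps.

\section{Background and basic objects}

Fix a maximal torus $T\subset G$ with cocharacter lattice $X_*(T)$, and put $\mathfrak t_\bR=X_*(T)\otimes\bR=i\Lie(T)$. We write $f^\alpha$ for $\exp(\alpha\log f)$. A \emph{metric} on a $G^c$-bundle is a reduction to $G$, that is, a section of the associated bundle with fibre $G^c/G$. Norms and traces are computed in a fixed faithful unitary representation of dimension $n$. The Laplacian is $\Delta=\Div\nabla$.

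\subsection{ALF spaces}

Write the points of $\bR^3$ as $(z_0,t)\in\bC\times\bR$, and let $r$ be the Euclidean norm. For $k\in\bZ$ put $V=1+k/2r$. Let $M=(r_0,\infty)\times N$ be the circle bundle over $\{r>r_0\}$ with connection form $\eta$ satisfying $d\eta=*dV$. Here $*$ is the Hodge star of $\bR^3$. The generator $\xi$ of the circle action has period $2\pi$, and $r_0$ will be increased whenever convenient. The Gibbons--Hawking metric
\[g_0=V(|dz_0|^2+dt^2)+V^{-1}\eta^2\]
is hyperk\"ahler. One of its complex structures, $I_0$, has $dz_0$ and $Vdt+i\eta$ as its $(1,0)$-forms. The anti-self-dual and self-dual forms are respectively
\begin{equation}\label{asd}
\eta\wedge a+V{*a}\qquad\text{and}\qquad-\eta\wedge a+V{*a},
\end{equation}
with $a$ a horizontal $1$-form. On $\{r\pm t>0\}$ there are $I_0$-holomorphic functions $w^0_\pm$, of weight $\pm1$ for the circle action, with
\[|w^0_\pm|^2=e^{\pm2t}(r\pm t)^k,\qquad w^0_+w^0_-=z_0^k.\]

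The notation $u=\sO(r^{-p})$ means that $|\nabla^ju|=O(r^{-p-j})$ for all $j\ge0$. If this holds for every $p$ we write $u=\sO(r^{-\infty})$.

\begin{definition}
An \emph{ALF gravitational instanton} is a complete connected hyperk\"ahler $4$-manifold $(X,g)$ which is identified outside a compact set with $M/\Gamma$, in such a way that the metric and complex structures differ from those of $M$ by $\sO(r^{-3})$. The group $\Gamma$ is either trivial (the \emph{cyclic} case) or generated by an involution $\gamma$ which covers $-1$ on $\bR^3$ and reverses $\eta$ (the \emph{dihedral} case).
\end{definition}

By Minerbe \cite{Mi} and Chen and Chen \cite{CC}, every ALF hyperk\"ahler $4$-manifold in the usual sense has this form after scaling; see also \cite[Section 3]{Fo}. The cyclic ones are the Gibbons--Hawking spaces with potential $1+\sum_{i=1}^k1/2|x-x_i|$, where $k\ge0$, and we take $\sum x_i=0$. The dihedral space $D_m$ has $k=2m-4$. Given one of the complex structures $I$ of $X$, rotate $\bR^3$ so that $I-I_0=\sO(r^{-3})$. Objects on the end of $X$ are pulled back to $M$ without comment.

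Three elementary facts will be used repeatedly.

First, let $\delta>0$ be small. For $x$ far out, unwrap the circle fibres over the ball of radius $r(x)/2$ in $\bR^3$, and take the ball of radius $\delta r(x)$ about a lift of $x$. After rescaling, these \emph{unwrapped balls} converge smoothly to a Euclidean ball. Elliptic estimates therefore hold on them uniformly.

Second, the Lie derivative satisfies
\begin{equation}\label{killing}
L_\xi g=\sO(r^{-\infty}).
\end{equation}
Indeed $L_\xi^jg=L_\xi^j(g-g_0)=\sO(r^{-3-j})$ for $j\ge1$. These tensors have mean zero on the fibres, so each is bounded by a multiple of the next.

Third,
\begin{equation}\label{poisson}
\text{if } f=\sO(r^{-5/2})\text{ on }X,\text{ then }-\Delta u=f\text{ has a solution }u=\sO(r^{-1/2}),
\end{equation}
and $u\ge0$ when $f\ge0$. To see this, note that $-\Delta r^{-1/2}\sim\frac14r^{-5/2}$. Hence $X$ has a Green function, and potentials of compactly supported functions are $O(r^{-1/2})$. Adding such a potential to a cut-off multiple of $r^{-1/2}$ gives a global barrier. Derivatives are then estimated on unwrapped balls.

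\subsection{Holomorphic coordinates at infinity}

The next lemma is explicit in the cyclic case. The dihedral spaces were compactified in \cite{CC}, and the construction of the function $Z$ below follows Chen and Chen. We give a proof because the estimates are needed.

\begin{lemma}\label{coords}
\textup{(a)} For large $R$ there are $I$-holomorphic functions $z,w$ mapping an open set $W_\infty\subset M$ biholomorphically onto $\{|z|>R\}\times\bC^*$. The functions $z-z_0$ and $\log(w/w^0_+)$ tend to zero with all derivatives, uniformly as $|z_0|\to\infty$. Moreover $z^2=z_0^2+\sO(r^{-1/2})$, and $z\circ\gamma=-z$ in the dihedral case.

\textup{(b)} For every $R'$ and all large $t_1$, the tubes $\{|z_0|<R',\ \pm t>t_1\}$ carry $I$-holomorphic coordinates $z_\pm,w_\pm$ such that $z_\pm-z_0$, $\log(w_\pm/w^0_\pm)$ and all their derivatives are $O(1/|t|)$.
\end{lemma}

\begin{proof}
(a) In the cyclic case take $z=z_0$. In the dihedral case $\Delta z_0^2=\sO(r^{-3})$, so \eqref{poisson} gives a harmonic function $Z=z_0^2+\sO(r^{-1/2})$ on $X$. The form $\db Z$ is harmonic and tends to zero. Since $X$ is Ricci-flat, it vanishes by the Bochner formula and the maximum principle. Let $z$ be the square root of $Z$ close to $z_0$. In both cases put $W_\infty=\{|z|>R\}$.

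Let $s_0=\log w^0_+$. On $\{|z_0|>1\}$ the metric is uniformly equivalent to the Euclidean metric in the coordinates $(z_0,s_0)$, with bounded derivatives. For large $R$, the pair $(z,s_0)$ therefore identifies $W_\infty$ smoothly with $\{|z|>R\}\times\bC/2\pi i\bZ$. In these coordinates the vectors of type $(0,1)$ are spanned by
\[Y_1=\partial_{\bar s_0}-m_1\partial_{s_0},\qquad Y_2=\partial_{\bar z}-m_2\partial_{s_0},\]
where the $m_j$ and their derivatives are $O(r^{-3})$. The bracket $[Y_1,Y_2]$ has type $(0,1)$ and is a multiple of $\partial_{s_0}$, so it is zero.

For $0\le\kappa\le1$ put
\begin{equation}\label{kernel}
E_\kappa(s)=\frac1\pi\,\frac{e^{\kappa s}}{e^s-1}.
\end{equation}
This is a fundamental solution of $\partial_{\bar s}$ on the cylinder, for functions with monodromy $e^{2\pi i\kappa}$. The operator $Sv=\partial_s(E_1*v)$ is a Fourier multiplier of modulus one. On each cylinder $z=\text{const}$, solve $v=m_1(1+Sv)$ in $L^2$ and put $u=E_1*v$. Then $Y_1(s_0+u)=0$. The equation for $v$ shows that $v$ and its $z$-derivatives have $L^1$ and $L^2$ norms $O(|z|^{-2})$. With interior estimates, it follows that $u$ and its derivatives are $O(|z|^{-2})$ and tend to zero as $t\to-\infty$.

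Thus $w=e^{s_0+u}$ maps each cylinder biholomorphically onto $\bC^*$. The function $Y_2(s_0+u)$ is killed by $Y_1$, is bounded, and tends to zero at one end. By Liouville's theorem it vanishes, so $w$ is holomorphic.

(b) Consider the upper tube and put $\sigma_0=\operatorname{Re}s_0$. Define
\[p=|z_0|^2+4R'^2(t_0/\sigma_0)^{1/2},\qquad \Omega=\{p<4R'^2\},\qquad \phi=|z_0|^2-2\log\sigma_0.\]
Replacing $I_0$ by $I$ changes the Levi form of $|z_0|^2$ on $\Omega$ by $O(\sigma_0^{-3})$. So for large $t_0$, the function $p$ is strictly plurisubharmonic on $\Omega$, and $i\partial\db\phi\ge c\,\sigma_0^{-2}\omega$, where $\omega$ is the K\"ahler form. The K\"ahler metric $\omega-i\partial\db\log(4R'^2-p)$ on $\Omega$ is complete, and the canonical bundle has a parallel trivialization.

The $L^2$ theorem of H\"ormander and Demailly \cite{De} now says that every $\db$-closed $(0,1)$-form $f$ on $\Omega$ can be written as $\db u$ with
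\[\int_\Omega|u|^2\sigma_0^2\le C\int_\Omega|f|^2\sigma_0^4,\]
provided the right side is finite. This applies to $\db z_0$ and $\db s_0$, which are $O(\sigma_0^{-3})$. Interior estimates show that the two solutions $u$ and their derivatives are $O(1/t)$ on the stated tube. Subtracting them from $z_0$ and $s_0$ gives $z_+$ and $\log w_+$. The lower tube is treated in the same way.
\end{proof}

Add to $M$ the curves $D_\pm=\{w_\pm=\infty\}$, which over $W_\infty$ are $\{w=\infty\}$ and $\{w=0\}$. Add also the curve $D_\infty=\{z=\infty\}$, with coordinate $wz^{-\lfloor k/2\rfloor}$. The changes of coordinates extend by Riemann's theorem. This gives a complex surface $\overline M$ in which each $D_\pm$ is a projective line with coordinate $z=z_\pm$.

In the dihedral case $w\,(w\circ\gamma)/z^k$ is a function of $z$, regular and nonzero at infinity. So $\gamma$ extends to $\overline M$. It exchanges $D_+$ and $D_-$ and has two fixed points on $D_\infty$. In both cases put $\overline X=X\cup\overline M/\Gamma$. The function $z$, or $Z$, fibres this compact surface over $\bP^1$ with rational general fibre. Hence $\overline X$ is a rational surface, with two ordinary double points in the dihedral case.

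\subsection{The Dirac models}

Let $\alpha\in\mathfrak t_\bR$ and $\nu\in X_*(T)$, and put
\[\mu=\nu-k\alpha.\]
Consider the $I_0$-holomorphic $T^c$-bundle on $M$ with frames $e^0_\pm$ over $\{r\pm t>0\}$, related by $e^0_+=e^0_-z_0^\nu$. Give it the metric which equals
\[e^{2t\alpha}(r\pm t)^{\pm\nu}\]
in these frames. Let $P_0$ be the induced $G$-bundle and $A_0$ the Chern connection. Its curvature is $\mu\,\db\partial\log(r+t)$. This is anti-self-dual for $g_0$, because $\log(r+t)$ is harmonic. The holonomy around the fibres tends to $e^{-2\pi i\alpha}$.

\begin{definition}
A \emph{type} $\tau$ is a pair $(\alpha,\nu)$ together with a lift of the action of $\Gamma$ to $P_0$ which preserves $A_0$.
\end{definition}

The model must be made holomorphic for $I$. Let $\chi$ be a smooth function of $t/r$ which is $0$ for $t\ge|z_0|$ and satisfies $\chi(-x)=1-\chi(x)$. Declare the multivalued frames
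\[\ve_+=e^0_+\,(w^0_+)^{-\alpha}(z/z_0)^{\chi\mu},\qquad \ve_-=e^0_-\,(w^0_-)^{\alpha}(z/z_0)^{(\chi-1)\mu}\]
to be $I$-holomorphic. They are defined on $W_\infty\cup\{\pm t\ge|z_0|\}$. They have constant monodromy, equal to $e^{-2\pi i\alpha}$ around the fibres, and they satisfy $\ve_+=\ve_-z^\mu$. So they make $P_0^c$ into a holomorphic bundle $\pP_\tau$ on $(M,I)$. In these frames the metric is
\begin{equation}\label{weight}
\varpi_\pm^{\pm\mu},\qquad\text{where }\varpi_\pm\text{ is uniformly comparable to }r\pm t.
\end{equation}

Since $\log(z/z_0)=\sO(r^{-5/2})$ for $|t|\le|z_0|$, the Chern connection of $\pP_\tau$ is $A_\tau=A_0+\mu\otimes c$ with a scalar $1$-form $c=\sO(r^{-3})$. Consequently
\begin{equation}\label{modelcurv}
F_{A_\tau}=\sO(r^{-2}),\qquad\Lambda F_{A_\tau}=\sO(r^{-4}).
\end{equation}
In the dihedral case, $\gamma$ reverses both $c$ and $\db\partial\log(r+t)$. Its lift preserves $F_{A_0}$, and so it reverses the parallel section $\mu$. Hence the lift preserves $A_\tau$.

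\section{Framed instantons, scattering and parahoric bundles}

\subsection{Framed instantons}

\begin{definition}
A \emph{framing of type $\tau$} of an instanton $(P,A)$ on $X$ is a $\Gamma$-equivariant isomorphism $\iota:P_0\to P$ near infinity such that
\[\iota^*A-A_0=\sO(r^{-1-\e})\qquad\text{for some }\e>0.\]
Two framed instantons are isomorphic if there is an isomorphism $f$ of bundles with connection such that $\iota'^{-1}f\iota\to1$ at infinity. The set of isomorphism classes is $\pM_\tau(G,X)$.
\end{definition}

A framed instanton has curvature $\sO(r^{-2})$, and hence finite action.

\subsection{Parahoric bundles}

Let $C\subset G$ be the centralizer of $e^{2\pi i\alpha}$, and let $L$ be the centralizer of $\mu$ in $C^c$. Put
\[Q_\pm=\{q\in C^c:\ x^{\pm\mu}q\,x^{\mp\mu}\text{ converges in $C^c$ as }x\to+\infty\}.\]
Taking the limit defines homomorphisms $Q_\pm\to L$ with unipotent kernels. For generic $\alpha$, all of $C^c$, $Q_\pm$ and $L$ are equal to $T^c$.

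Let $\pG$ be the sheaf on $\overline M\setminus D_\infty$ of holomorphic automorphisms $g$ of $\pP_\tau$ such that $g$ and $g^{-1}$ are locally bounded near $D_\pm$. The next lemma shows that this is a condition on Laurent expansions, of the kind that defines a parahoric subgroup of a loop group.

\begin{lemma}\label{laurent}
\textup{(a)} Near a point of $D_\pm\setminus D_\infty$, a holomorphic automorphism belongs to $\pG$ if and only if its matrix in the frame $\ve_\pm$ is $\bar g(z)+O(e^{-c|t|})$, where $c>0$ and $\bar g$ is a holomorphic map to $Q_\pm$.

\textup{(b)} The sections of $\pG$ over $\{R<|z|<\infty\}\times\bP^1$ are the holomorphic functions of $z$ with values in $L$.
\end{lemma}

\begin{proof}
Consider a matrix entry of $T$-weight $\beta$ in the frame $\ve_+$. It has an expansion $\sum g_\kappa(z)w^\kappa$ over $\kappa\in\beta(\alpha)+\bZ$. By \eqref{weight}, its norm carries the factor $\varpi_+^{\beta(\mu)/2}$. Near $D_+$ the function $\varpi_+$ is comparable to $\log|w|$. So the entry is bounded exactly when each term has either $\kappa<0$, or $\kappa=0$ and $\beta(\mu)\le0$. Applying this to $g$ and $g^{-1}$ gives (a) at $D_+$. At $D_-$ the inequalities are reversed. If both sets of conditions hold, only the terms with $\kappa=\beta(\mu)=0$ remain, which gives (b).
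\end{proof}

\begin{definition}\label{par}
A \emph{framed parahoric bundle of type $\tau$} is a holomorphic $G^c$-bundle $\pP$ on $X$ with the following $\Gamma$-invariant data.
\begin{enumerate}
\item An extension across $D_\pm\setminus D_\infty$ as a $\pG$-torsor. This is a maximal atlas of holomorphic isomorphisms $\varphi:\pP_\tau\to\pP$, defined on punctured neighbourhoods of the points of $D_\pm\setminus D_\infty$, whose transition maps lie in $\pG$.
\item A chart $\varphi_\infty$ of this atlas defined on all of $W_\infty$, for some $R$. It is given up to restriction, and up to holomorphic $L$-valued functions of $z$ which tend to $1$ at infinity.
\end{enumerate}
The limits $\bar g$ of the transition maps define a $Q_\pm$-bundle on $D_\pm\cong\bP^1$, extended over $z=\infty$ by means of $\varphi_\infty$. It is required that
\begin{enumerate}
\item[(3)] the induced $L$-bundles on $D_+$ and $D_-$ are holomorphically trivial.
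\end{enumerate}
The set of isomorphism classes is $\pM^{par}_\tau(G^c,\overline X)$.
\end{definition}

When $L=T^c$, condition (3) only says that the degrees along $D_\pm$ are those of the model.

\subsection{From instanton to parahoric bundle}

The curvature of an instanton has type $(1,1)$, so $A^{0,1}$ makes $P^c$ into a holomorphic bundle $\pP$.

\begin{proposition}\label{scatter}
Let $(P,A,\iota)$ be a framed instanton of type $\tau$. For large $R$ there are holomorphic isomorphisms $\varphi_\infty,\varphi_\pm:\pP_\tau\to\pP$, defined on $W_\infty$ and on the ends of the tubes $\{|z_\pm|<2R\}$, such that
\[\iota^{-1}\varphi_\infty=1+O(|z|^{-\e}),\qquad\iota^{-1}\varphi_\pm\to1\ \text{ uniformly as }t\to\pm\infty.\]
They make $\pP$ into a framed parahoric bundle, whose class depends only on the class of $(P,A,\iota)$.
\end{proposition}

\begin{proof}
Take $\e\le1$ and put $a=(\iota^*A-A_\tau)^{0,1}$. The map $\iota\circ e^u$ is holomorphic if and only if
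\begin{equation}\label{dbar}
\db u=-\mathcal N(u)\,a,\qquad \mathcal N(u)=\frac{\ad u}{e^{\ad u}-1}.
\end{equation}
Here $u$ is a small section of $\ad\pP_\tau$, and $\db$ is the ordinary operator in the frame $\ve_+$.

\emph{Scattering along the cylinders.} On $W_\infty$ write $w=e^s$ and $\sigma=\operatorname{Re}s$. Fix $z$. The component of $u$ of weight $\beta$, where $\beta$ is a root or zero, has monodromy $e^{2\pi i\beta(\alpha)}$. Its norm carries the factor $\varpi_+^{\beta(\mu)/2}$. Up to a uniformly bounded error, $\log\varpi_+$ is an increasing function of $\sigma$ with derivative $O(1/R)$, and it runs from $-\infty$ to $+\infty$. Let $\mathcal E$ act on this component by convolution with the kernel \eqref{kernel}, where
\[\kappa=\begin{cases}\text{the fractional part of }\beta(\alpha)&\text{if }\beta(\alpha)\notin\bZ,\\ 1&\text{if }\beta(\alpha)\in\bZ\text{ and }\beta(\mu)\le0,\\ 0&\text{if }\beta(\alpha)\in\bZ\text{ and }\beta(\mu)>0.\end{cases}\]

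For $0<\kappa<1$ the kernel decays exponentially in both directions. The kernels $E_1$ and $E_0$ decay exponentially in one direction and are bounded in the other. They have been chosen so that the factor in the norm does not increase in that other direction. Hence, for large $R$, the kernel of $\mathcal E$ has norm at most $C(1+1/d)$, where $d$ is the distance on the cylinder.

Let $\mathcal B$ be the Banach space of continuous sections over the cylinder which tend in norm to $0$ as $\sigma\to-\infty$ and to a constant in $\Lie(L)$ as $\sigma\to+\infty$. If $|f|\le r^{-1-\e}$, then $|\mathcal Ef|\le C|z|^{-\e}$, and $\mathcal Ef\in\mathcal B$ by dominated convergence. For large $R$, the contraction principle therefore gives a unique small solution $u\in\mathcal B$ of
\[u=-\mathcal E\big(\mathcal N(u)a_{\bar s}\big),\]
and $u=O(|z|^{-\e})$. The operator $\mathcal E$ does not depend on $z$, and the norms for nearby $z$ are equivalent. So $u$ is a smooth $\mathcal B$-valued function of $z$.

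This solves the $d\bar s$ component of \eqref{dbar}. The gauge transformation $e^u$ thus takes $\db+a$ to $\db+b\,d\bar z$, where $b=e^{-u}(\partial_{\bar z}+a_{\bar z})e^u$ lies in $\mathcal B$. Integrability gives $\partial_{\bar s}b=0$. As in Lemma \ref{laurent}(b), $b$ is constant on each cylinder. It tends to zero at one end, so $b=0$. Hence $\varphi_\infty=\iota e^u$ is holomorphic.

Let $\ell_\pm(z)\in L$ be the limits of $e^u$ as $\sigma\to\pm\infty$. Then $\ell_-=1$. Letting $\sigma\to+\infty$ in the equation $b=0$ shows that $\ell_+$ is holomorphic. It equals $1+O(|z|^{-\e})$, so it extends over $z=\infty$.

\emph{The tubes.} On the upper tube use the coordinates $(z_+,w_+)$, and integrate only over $\sigma>t_1$. Define $\mathcal E$ as before, except that $\kappa=0$ when $\beta(\alpha)\in\bZ$ and $\beta(\mu)=0$. The same argument solves the $d\bar s$ component of \eqref{dbar}, now with $u\to0$ as $\sigma\to+\infty$.

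The remaining coefficient $b$ is a smooth function of $z_+$, of size $O(t_1^{-\e})$. It takes values in the Banach Lie algebra of sections over the half-cylinder which are holomorphic, bounded and tend to zero. For large $t_1$, the Cauchy kernel and the contraction principle solve $\partial_{\bar z_+}v=-\mathcal N(v)b$ in this algebra over $\{|z_+|\le2R\}$. Put $\varphi_+=\iota e^ue^v$. The lower tube is symmetric.

\emph{The parahoric structure.} The transition maps $\varphi_\pm^{-1}\varphi_\infty$ and their inverses are bounded, so they lie in $\pG$. Their images in $L$ are $\ell_\pm$. These extend over $\{R<|z|\le\infty\}$, which proves condition (3).

The resulting atlas consists of all charts $\varphi$ for which $\iota^{-1}\varphi$ and its inverse are locally bounded. By Lemma \ref{laurent}(b), the class of $\varphi_\infty$ is characterized by the condition that $\iota^{-1}\varphi_\infty\to1$ as $z\to\infty$. Both descriptions are $\Gamma$-invariant and depend only on the class of the framed instanton.
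\end{proof}

This defines the map $\pH$ of Theorem \ref{main}.

\section{Asymptotic theory of instantons}

This section proves Theorem \ref{main}(a). The separation into rapidly decaying massive modes and a massless remainder follows the pattern set by Jaffe and Taubes \cite{JT}. The remainder is a monopole, in general non-abelian, and the Hopf fibration is used to control it.

Let $A$ be an instanton of finite action with curvature $F$. We use Uhlenbeck's small action estimate \cite[Chapters 2 and 4]{DK}: if an instanton on a unit ball of bounded geometry has small enough action, then $|\nabla^jF|\le C_j\|F\|_{L^2}$ at the centre. In particular every $\nabla^jF$ lies in $L^2$ and tends to zero at infinity.

\subsection{The holonomy and the massive modes}

Let $U$ be the holonomy of $A$ around the fibres of $M$. It is a section of $\Ad P$ with $\nabla_\xi U=0$. A character of $G$ evaluated on $U$ is a function on the exterior of a ball in $\bR^3$, whose gradient is bounded and square integrable. By the Sobolev inequality it differs from a constant by a function in $L^6$, so it has a limit at infinity. Therefore $U$ tends uniformly to the conjugacy class of some element $u_0$.

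By the slice theorem, near infinity there is a unique decomposition
\[U=U_0\exp(2\pi\psi),\]
in which $U_0$ is conjugate to $u_0$ and $\psi$ is a small section of $\ad P$ fixed by $U_0$. Both are smooth equivariant functions of $U$. Hence $\nabla_\xi\psi=0$, all derivatives of $\psi$ are bounded, and $\psi\to0$.

The connection $B=A+\psi\eta$ has holonomy $U_0$ around the fibres. Its parallel transport along the fibres is a flow on $P$. The Lie derivative along this flow acts on $\ad P$-valued forms by $\pL=i_\xi d_A+d_Ai_\xi+[\psi,\cdot\,]$. The derivative of $A$ along the flow is
\[b=i_\xi F-d_A\psi=i_\xi F_B.\]

\begin{lemma}\label{massive}
One has $b=\sO(r^{-\infty})$ and $d_AU_0=\sO(r^{-\infty})$.
\end{lemma}

\begin{proof}
On each fibre, $\pL$ is a skew-adjoint operator whose spectrum is a fixed discrete set determined by $u_0$. So in $L^2$ of the fibre,
\begin{equation}\label{gap}
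\|v\|\le C\|\pL v\|\qquad\text{for }v\perp\ker\pL,
\end{equation}
with $C$ independent of the fibre.

Up to sign, $U_0^{-1}d_AU_0$ is the integral of $b$ around the fibre, taken using the flow. The conjugacy class of $U_0$ is constant, so this integral is orthogonal to the fixed space of $\Ad U_0$. This says that $b\perp\ker\pL$. It also shows that the second assertion follows from the first.

Put $f=\pL F$, which is also orthogonal to $\ker\pL$. The Bianchi identity and the relation $i_\xi b=0$ give
\[f=d_Ab,\qquad d_Af=[F\wedge b],\qquad \pL b=i_\xi f+[\psi,b].\]
The last identity and \eqref{gap} give $\|b\|\le C\|f\|$ on distant fibres. Applying $\pL$ to the equation $*_gF=-F$ and using \eqref{killing} gives $*_gf=-f+\sO(r^{-\infty})$. Hence
\[|d_Af|+|d_A^*f|\le C|F||b|+O(r^{-\infty}).\]

Fix $p$, and let $\rho=\rho_0(r)\min(r,r_2)^p$. Here $\rho_0$ is a cut-off function equal to $0$ for $r\le r_1$ and to $1$ for $r\ge r_1+1$. At infinity, the curvatures of $g$ and $A$ and the difference $\pL-\nabla_\xi$ all tend to zero. So \eqref{gap} and the Weitzenb\"ock formula give, in $L^2(M)$ and for large $r_1$,
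\begin{align*}
\|\rho f\|&\le C\big(\|d_A(\rho f)\|+\|d_A^*(\rho f)\|\big)\\
&\le C\Big(\frac p{r_1}+\sup_{r\ge r_1}|F|\Big)\|\rho f\|+C(p,r_1).
\end{align*}
Choose $r_1$ so large that the first term can be absorbed, and let $r_2\to\infty$. Then $r^pf$, and therefore $r^pb$, lies in $L^2$ for every $p$. All derivatives of $b$ are bounded, so interpolation on unit balls finishes the proof.
\end{proof}

\subsection{Quadratic decay}

\begin{lemma}\label{quadratic}
One has $\psi=\sO(r^{-1})$ and $F=\sO(r^{-2})$.
\end{lemma}

\begin{proof}
Since $F$ is anti-self-dual, $*_gi_\xi F=\pm\xi^\flat\wedge F$. Therefore $d_A^*(V^2i_\xi F)=\pm{*_g}(d(V^2\xi^\flat)\wedge F)$. Now
\[d(V^2\xi^\flat)=-\eta\wedge dV+V{*dV}+O(r^{-4}),\]
and the leading term is self-dual for $g_0$ by \eqref{asd}. With Lemma \ref{massive}, this gives
\begin{equation}\label{psi}
d_A^*(V^2d_A\psi)=O(r^{-4}).
\end{equation}
Kato's inequality yields $\Div(V^2\nabla|\psi|)\ge-Cr^{-4}$. On the other hand,
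\[\Div\big(V^2\nabla(r^{-1}-r^{-3/2})\big)=-\tfrac34r^{-7/2}+O(r^{-4}).\]
As $\psi\to0$, the maximum principle gives $|\psi|\le C/r$.

By \eqref{psi}, $\Div(V^2\nabla|\psi|^2)=2V^2|d_A\psi|^2+O(r^{-5})$. Integrate this against a cut-off function for the shell $\{r_1<r<2r_1\}$. Since $|F|\le C|i_\xi F|\le C|d_A\psi|+O(r^{-\infty})$, the action in the shell is at most $C/r_1$.

An unwrapped ball of radius $\delta r$ covers its image at most $C\delta r$ times. Its action is therefore at most $C\delta$. For small $\delta$, the small action estimate on the rescaled ball gives $F=\sO(r^{-2})$. The derivatives of $\psi$ are then controlled by $d_A\psi=i_\xi F-b$.
\end{proof}

\subsection{The Hopf fibration at infinity}

Replace $A$ by the nearest connection for which $U_0$ is parallel, and then average it over the flow. The average is invariant, because the time $2\pi$ map $U_0$ fixes the new connection. These changes do not affect $\nabla_\xi$, and by Lemma \ref{massive} they are $\sO(r^{-\infty})$. So we may assume that $b=0$ and $d_AU_0=0$, and that the $g_0$-self-dual part of $F$ is $\sO(r^{-5})$.

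Now $F_B$ is horizontal, and $F=F_B+\eta\wedge d_B\psi-\psi\,{*dV}$. Put $\Phi=V\psi$. By \eqref{asd},
\begin{equation}\label{bog}
F_B=*d_B\Phi+\sO(r^{-5}),
\end{equation}
which is the Bogomolny equation up to a small error. Put $\Psi=2r\Phi$, so that $\Psi=\sO(1)$.

\begin{lemma}\label{hopf}
For some $\e>0$ one has $d_B\Psi=\sO(r^{-1-\e})$.
\end{lemma}

\begin{proof}
The fixed space of $\Ad U_0$ is a bundle of Lie algebras, in which $F_B$ and $\Phi$ take their values. The flow has period $2\pi$ on it. So it descends, with its connection, to the exterior of a ball in $\bR^3$. There it splits into a trivial flat central part and the adjoint bundle of a compact semisimple group. By \eqref{bog} and the Bianchi identity, $d_B^*d_B\Phi=\sO(r^{-6})$. The central part of $\Phi$ is thus a constant multiple of $1/r$ up to $\sO(r^{-2})$, as required. It remains to treat the semisimple part.

Flat $\bR^4\setminus\{0\}$ is the Gibbons--Hawking space with potential $1/2r$, and its projection to $\bR^3$ is the Hopf map. Let $\hat\eta$ be its connection form. The connection $\hat A=B-\Psi\hat\eta$ on the exterior of a ball in $\bR^4$ has curvature
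\[\hat F=\hat\eta\wedge d_B\Psi+\frac1{2r}{*d_B\Psi}+(F_B-*d_B\Phi).\]
Use the conformally equivalent metric on the cylinder $\bR\times S^3$, with coordinate $y=\log r$. In this metric $|\hat F|$ is comparable to $r|d_B\Psi|$ up to $O(e^{-3y})$. Its self-dual part is $O(e^{-3y})$, and all its covariant derivatives are bounded.

On $\bR^3$ we have
\[\Div(r^{-2}\nabla|\Psi|^2)=2r^{-2}|d_B\Psi|^2+O(r^{-7}),\qquad\Div(r^{-2}\nabla r)=0.\]
Apply Green's identity to $|\Psi|^2$ and $r$. The boundary terms are bounded, so $\int r^{-1}|d_B\Psi|^2<\infty$. This says that $\hat A$ has finite action. In particular $\hat F\to0$ as $y\to\infty$.

The rest is the standard Chern--Simons argument. A connection on $S^3$ with small curvature has a gauge in which its $W^{1,2}$ norm is bounded by a multiple of the $L^2$ norm of its curvature. In that gauge its Chern--Simons integral is bounded by a multiple of the square of this norm. Let $J(y)$ be the action of $\hat A$ on $[y,\infty)\times S^3$. For large $y$, the Chern--Weil integral over this region and the Chern--Simons integral of the slice are both small, so they agree up to sign. Hence
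\[J(y)\le-CJ'(y)+Ce^{-6y},\]
and $J$ decays exponentially. By interpolation, $\hat F$ and all its derivatives are $O(e^{-\e y})$ for some $\e>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(a)}]
By \eqref{bog} and Lemma \ref{hopf},
\[F_B=\Psi\,{*d}(1/2r)+\sO(r^{-2-\e}),\qquad i_\xi F_B=0.\]
The leading term has no radial component. Identify the restrictions of $P$ to the slices $\{r\}\times N$ by radial parallel transport for $B$. Integrating in $r$ gives
\[B=B_\infty+\sO(r^{-1-\e}),\qquad\Psi=\Psi_\infty+\sO(r^{-\e}).\]
Here $B_\infty$ is a connection on $N$, the section $\Psi_\infty$ is parallel, and $F_{B_\infty}=\Psi_\infty\,{*d}(1/2r)$. Therefore
\[A=A_\infty+\sO(r^{-1-\e}),\qquad A_\infty=B_\infty-\frac{\Psi_\infty}{2rV}\,\eta.\]

The fibre generates $\pi_1(N)$. So the holonomy group of $B_\infty$ is generated by the one-parameter group of $\Psi_\infty$ and by a conjugate of $u_0$ which commutes with it. These lie in a common maximal torus. We may thus regard $A_\infty$ as a $T$-connection, and write $u_0=e^{-2\pi i\alpha}$ and $\Psi_\infty=-i\mu$.

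With respect to $I_0$, the curvature of $A_\infty$ is $\mu\,\db\partial\log(r+t)$, because both forms are anti-self-dual and they have the same contraction with $\xi$. On $\{r\pm t>0\}$ a $T$-connection is determined by its curvature and its limiting holonomy. So $A_\infty$ has holomorphic frames there with metrics $|w^0_\pm|^{\pm2\alpha}(r\pm t)^{\pm\mu}$. Their transition function has modulus $|z_0|^\nu$, where $\nu=\mu+k\alpha$. It is single-valued, so $\nu\in X_*(T)$ and $A_\infty$ is the model $A_0$.

Finally, $\gamma$ inverts $U$ and $U_0$ and reverses $\psi$ and $\eta$. So the averaging, the connection $B$ and the radial identification are all $\Gamma$-equivariant. This provides the lift of $\Gamma$ and shows that the framing is equivariant.
\end{proof}

\section{The correspondence}

Instantons inducing a given holomorphic bundle correspond to metrics $H$ on it with $\Lambda F_H=0$. For two metrics put
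\[h=K^{-1}H,\qquad d(H,K)=\log\frac{\tr h+\tr h^{-1}}{2n}\ge0.\]
This quantity controls $|\log h|$, and it is comparable to $|\log h|^2$ when it is small. Three known results for holomorphic vector bundles on K\"ahler manifolds are needed.
\begin{enumerate}
\item[(A)] (Simpson \cite[Lemma 3.1]{Si}.) One has $\Delta d(H,K)\ge-C_0(|\Lambda F_H|+|\Lambda F_K|)$, with a universal constant $C_0$.
\item[(B)] (Donaldson \cite{Do92}.) On a compact connected K\"ahler manifold with non-empty boundary, the heat flow $H^{-1}\dot H=-2i\Lambda F_H$ with initial and boundary values $K$ exists for all time. It converges to the unique metric with $\Lambda F_H=0$ which equals $K$ on the boundary.
\item[(C)] (Bando and Siu \cite[Proposition 1]{BS}; see \cite[Appendix C]{JW}.) On a ball of bounded geometry, suppose that $F_K$ and its covariant derivatives are bounded, that $\Lambda F_H=0$, and that $\log h$ is bounded. Then every derivative of $\log h$ is bounded on a smaller ball, in terms of these bounds only.
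\end{enumerate}
As in \cite{Sm}, the flow in (B) is also a parabolic equation for sections of the bundle with fibre $G^c/G$. By short-time existence and uniqueness, a solution starting in this closed subbundle stays in it. So (B) holds for metrics on $G^c$-bundles.

Theorem \ref{main}(b) consists of the following two propositions.

\begin{proposition}\label{surj}
The map $\pH$ is surjective.
\end{proposition}

\begin{proof}
Let $\pP$ be a framed parahoric bundle of type $\tau$. There are four steps.

(i) \emph{The charts are straightened.} In the dihedral case $\gamma^*\varphi_\infty=\varphi_\infty\ell$, where $\ell(\infty)=1$ and $\gamma^*\ell=\ell^{-1}$. After increasing $R$, replace $\varphi_\infty$ by the invariant chart $\varphi_\infty\ell^{1/2}$.

The $Q_+$-bundle on $D_+$ is trivial. Indeed, its $L$-bundle is trivial, the kernel of $Q_+\to L$ is unipotent, and $H^1(\bP^1,\pO)=0$. Choose the trivialization which agrees with $\varphi_\infty$ at $z=\infty$. After increasing $R$ again, it is represented on $|z|>R$ by $\varphi_\infty\exp v(z)$. Here $v$ is holomorphic with values in $\Lie(Q_+)$, it is $O(1/z)$, and it acts in the frame $\ve_+$.

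Cover $D_+\cap\{|z|\le2R\}$ by finitely many charts $\varphi_j$. Multiply them by $Q_+$-valued functions of $z_+$, so that they too represent this trivialization. By Lemma \ref{laurent}(a), the transition maps among the $\varphi_j$ and $\varphi_\infty\exp v$ are then $1+O(e^{-ct})$. By Cauchy's estimates their derivatives also decay exponentially.

(ii) \emph{An approximate solution is built.} Let $\chi_+$ be a smooth function of $t/r$ which is $0$ for $t\le|z_0|$ and $1$ for $t\ge2|z_0|$. Near infinity, on $\{t\ge-|z_0|,\ |z|>R\}$, put
\[\varphi=\varphi_\infty\exp(\chi_+v).\]
In the tube, glue this to the $\varphi_j$ one after another, by cutting off the logarithms of the transition maps. Do the same along $D_-$ in the cyclic case. In the dihedral case extend $\varphi$ by $\gamma$, which is possible because $\varphi=\varphi_\infty$ for $|t|\le|z_0|$. The result is a smooth $\Gamma$-equivariant isomorphism $\varphi:\pP_\tau\to\pP$ near infinity.

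The form $a=\varphi^{-1}\db\varphi$ is supported in the tubes and in the region $|z_0|\le|t|\le2|z_0|$. In the tubes it decays exponentially. In the other region $v=\sO(r^{-1})$, because the weights of $Q_+$ satisfy $\beta(\mu)\le0$ and $\varpi_+$ is comparable to $r$. Hence $a=\sO(r^{-2})$.

Transport the model metric by $\varphi$, and extend it to a metric $K$ on $\pP$ over $X$. This is possible because $G^c/G$ is contractible. Near infinity the Chern connection of $K$ is $A_\tau+a-a^*$. So by \eqref{modelcurv},
\[F_K=\sO(r^{-2}),\qquad\Lambda F_K=\sO(r^{-3}).\]

(iii) \emph{The heat flow is applied.} By \eqref{poisson} there is a function $u\ge0$ with $u=O(r^{-1/2})$ and $-\Delta u\ge C_0|\Lambda F_K|$. Exhaust $X$ by compact domains $X_j$ with smooth boundary. Let $H_j$ be the metric on $X_j$ given by (B). By (A) and the maximum principle, $d(H_j,K)\le u$. By (C), a subsequence converges smoothly on compact sets to a metric $H$ with
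\[\Lambda F_H=0,\qquad d(H,K)\le u.\]
In particular $\log h=O(r^{-1/4})$.

(iv) \emph{The behaviour at infinity is checked.} Apply (C) on the rescaled unwrapped balls. This gives $\log h=\sO(1)$, and interpolation improves it to $\log h=\sO(r^{-1/8})$. The map $\iota=h^{-1/2}\varphi$ takes the model metric to $H$. The Chern connection $A$ of $H$ satisfies
\[\iota^*A-A_0=\sO(r^{-9/8}).\]
So $\iota$ is a framing of type $\tau$. For every chart $\varphi'$ of the given atlas, $\iota^{-1}\varphi'$ and its inverse are locally bounded. Also $\iota^{-1}\varphi_\infty\to1$ as $z\to\infty$. By the last paragraph of the proof of Proposition \ref{scatter}, $\pH$ takes this framed instanton to the given parahoric bundle.
\end{proof}

The barrier argument in step (iii) is that of Bando \cite{Ba} and of Ni and Ren \cite{NR}.

\begin{proposition}\label{inj}
The map $\pH$ is injective.
\end{proposition}

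\begin{proof}
Let $f:\pP\to\pP'$ be an isomorphism between the parahoric bundles of two framed instantons. Let $H$ and $H'$ be their metrics, and put $\hat f=\iota'^{-1}f\iota$. By Proposition \ref{scatter} and Definition \ref{par}, $\hat f$ and its inverse are bounded, and $\hat f\to1$ uniformly as $|z_0|\to\infty$.

By (A), the function $v=d(f^*H',H)$ is subharmonic on $X$. It is bounded, and it tends to zero as $|z_0|\to\infty$. For fixed $R'$, the proportion of an unwrapped ball on which $|z_0|\le R'$ tends to zero as the centre goes to infinity. The mean value inequality on these balls shows that $v\to0$ at infinity in every direction. By the maximum principle, $v=0$.

So $f$ preserves the metrics, and hence the Chern connections. It follows that $d_{A_0}\hat f=O(r^{-1-\e})$. Every distant point is joined to a point with $t=0$ by a path of length $O(r)$ on which $r$ is constant. Therefore $\hat f\to1$ at infinity, and the two framed instantons are isomorphic.
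\end{proof}

\section{Parabolic bundles and rational maps}

\subsection{The cyclic spaces}

Let $X$ be cyclic, with centres $x_i=(z_i,t_i)$. The coordinates $w_\pm$ may then be taken to be the global holomorphic functions with
\[|w_\pm|^2=e^{\pm2t}\prod_i\big(|x-x_i|\pm(t-t_i)\big),\qquad w_+w_-=\prod_i(z-z_i).\]
They give the same compactification as those of Lemma \ref{coords}, because the ratios are bounded above and below. The equation $w_+w_-=\prod(z-z_i)$ exhibits $X$ as the minimal resolution of an affine conic bundle.

Let $P_+\subset G^c$ be the parabolic subgroup whose roots satisfy $(\beta(\alpha),\beta(\nu))\le(0,0)$ in the lexicographic order. Let $P_-$ be its opposite.

\begin{proposition}\label{algebraic}
Suppose that $X$ is cyclic, that $G$ is simply connected, and that $|\beta(\alpha)|<1$ for all roots $\beta$. Then $\pM_\tau(G,X)$ is in bijection with the isomorphism classes of algebraic $G^c$-bundles on $\overline X$ equipped with
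\begin{itemize}
\item a trivialization along $D_\infty$, and
\item reductions to $P_\pm$ along $D_\pm$, which are standard at $D_\pm\cap D_\infty$ in this trivialization,
\end{itemize}
such that the induced Levi bundle is trivial on $D_-$, and on $D_+$ is induced from $\pO(-1)$ by $\nu$.
\end{proposition}

\begin{proof}
Since $G$ is simply connected, $C$ is connected. By the assumption on the roots, it is the centralizer of $\alpha$. Hence $L$ is the common Levi subgroup of $P_\pm$.

The frames $e_\pm=\ve_\pm w_\pm^{\pm\alpha}$ are holomorphic and single-valued. Up to a constant, they satisfy
\[e_+=e_-\,z^\nu\prod_i(1-z_i/z)^\alpha.\]
Extend $\pP_\tau$ over $\overline M$, using $e_+$ along $D_+\setminus D_\infty$ and $e_-$ along $D_-\cup D_\infty$.

By Lemma \ref{laurent}(a), a section of $\pG$ near $D_+$ has the form $\bar g\exp v$, with $\bar g\in Q_+$ and $v$ exponentially small. In the frame $e_+$, the condition on a component of $v$ is that $v_\beta w_+^{\beta(\alpha)}\to0$. As $|\beta(\alpha)|<1$, this means that $v_\beta$ is regular along $D_+$, and vanishes there if $\beta(\alpha)\ge0$. The same applies at $D_-$, with the signs reversed. So $\pG$ is the sheaf of automorphisms of the extended bundle which take values in $P_\pm$ along $D_\pm$.

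A $\pG$-torsor is therefore an extension of $\pP$ across $D_\pm\setminus D_\infty$ with reductions to $P_\pm$. The frame $\varphi_\infty(e_-)$ extends it across $D_\infty$ and trivializes it there. Condition (3) of Definition \ref{par} says that the Levi bundles are those of the model, which are the ones stated.

Conversely, suppose the data of the proposition are given. The trivial bundle on $\bP^1$ is rigid, so the trivialization extends to $\{R<|z|\le\infty\}\times\bP^1$ for large $R$. The two reductions are opposite at $z=\infty$, and hence nearby. The extension can therefore be chosen so that both are constant. It is then unique up to an $L$-valued function of $z$ equal to $1$ at infinity. This recovers $\varphi_\infty$.

The proposition now follows from Theorem \ref{main} and GAGA.
\end{proof}

In particular, for fixed $\nu$ the moduli spaces for all $\alpha$ in an open alcove are in natural bijection with each other.

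\subsection{Calorons}

For a parabolic subgroup $P\subset G^c$, put $\hat P=\{g\in G^c[w^{-1}]:g(\infty)\in P\}$. The corresponding affine flag variety, in Kashiwara's form, is $G^c((w))/\hat P$. It classifies $G^c$-bundles on $\bP^1$ with a formal trivialization at $w=0$ and a reduction to $P$ at $w=\infty$.

Let $G$ be simple and simply connected. Based maps from $\bP^1$ to this variety are the same as $G^c$-bundles on $\bP^1\times\bP^1$ with a trivialization along $\{z=\infty\}\cup\{w=0\}$ and a reduction to $P$ along $\{w=\infty\}$ which is standard at $z=\infty$. This description goes back to Atiyah \cite{At}; for the form stated here see \cite{BFG}.

\begin{proof}[Proof of Corollary \ref{GMcor}]
Here $k=0$ and $\overline X=\bP^1\times\bP^1$, and the $P_\pm$ are opposite Borel subgroups. A $P_-$-bundle on $\bP^1$ with trivial Levi bundle is trivial. So the data along $D_-$ in Proposition \ref{algebraic} amount to the condition that the bundle is trivial along $D_-$. In that case the trivialization on $D_\infty$ extends uniquely along $D_-$. The condition along $D_+$ says only that the reduction has degree $-\nu$. The union over all $\nu$ is therefore the set of all based maps to $G^c((w))/\hat P_+$.
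\end{proof}

\begin{remark}
Suppose that $|\beta(\alpha)|<1$ for all roots, but that $\alpha$ is not regular. Let $P_\alpha$ be the parabolic subgroup whose roots satisfy $\beta(\alpha)\le0$. A based map to $G^c((w))/\hat P_\alpha$ determines a $C^c$-bundle on $D_+$. The roots in the nilradical of $Q_+$ have positive degree $-\beta(\nu)$. So the further reduction to $Q_+$ required by Proposition \ref{algebraic} is the Harder--Narasimhan reduction of this bundle. Thus $\pM_\tau(G,\bR^3\times S^1)$ is the set of based maps for which the $C^c$-bundle has splitting type $-\nu$ and its Harder--Narasimhan reduction is standard at infinity.
\end{remark}

\begin{example}
Let $X$ and $G$ be arbitrary, and take $\alpha=\nu=0$ with the trivial lift of $\Gamma$. Then $L=Q_\pm=G^c$, and $\pG$ is the sheaf of all holomorphic maps to $G^c$. In the dihedral case $\gamma$ acts trivially on the fibres over its two fixed points, so the extended bundle descends to $\overline X$. Theorem \ref{main} then says that framed instantons asymptotic to the trivial connection are the same as $G^c$-bundles on $\overline X$ trivialized along the whole boundary $\overline X\setminus X$. This is the literal analogue of Donaldson's theorem, and it holds in particular on the Atiyah--Hitchin manifold.

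For the Taub--NUT space, $X=\bC^2$, and $\overline X$ is obtained from $\bP^2$ by blowing up and down at infinity. A bundle which is trivial on an exceptional curve descends along the blow-down. So for every $G$ these instantons are in bijection with the framed $G^c$-bundles on $\bP^2$, the same objects that classify framed instantons on flat $\bR^4$.
\end{example}

\end{document}
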